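\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{nota}[lem]{Notation}
\newtheorem{para}[lem]{}
\numberwithin{equation}{lem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Cor}{\mathbf{Cor}}
\newcommand{\PST}{\mathbf{PST}}
\newcommand{\EST}{\mathbf{EST}}
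\newcommand{\RSC}{\mathbf{RSC}}
\newcommand{\Ztr}{\Z_{\mathrm{tr}}}
\newcommand{\et}{{\text{\rm\'et}}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\fppf}{\mathrm{fppf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\renewcommand{\div}{\operatorname{div}}

\title[Simple reciprocity sheaves]
{Simple reciprocity sheaves\\ and Bloch's conjecture modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the simple torsion reciprocity sheaves for the \'etale topology
over an algebraically closed field of characteristic $p$. Apart from constant
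sheaves, they are the sheaves of logarithmic forms and the sheaves of exact
forms. This extends Suslin's rigidity theorem to $p$-torsion. As a consequence,
the generalized Bloch conjecture for zero-cycles holds modulo $p$, in every
dimension and with arbitrary modulus. In particular, a smooth proper variety
has no global differential forms of positive degree if and only if its Chow
group of zero-cycles of degree zero is divisible over every separably closed
field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article classifies the simple torsion reciprocity sheaves for the \'etale
topology in characteristic $p$. We deduce that, modulo $p$, differential forms
govern zero-cycles in the way predicted by Bloch's conjecture.

\begin{para}\label{intro:bloch}
Let $X$ be a smooth proper connected scheme over an algebraically closed field
$k$. For a field $K\supset k$ let $A_0(X_K)\subset\CH_0(X_K)$ be the group of
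zero-cycle classes of degree zero. In characteristic zero, consider the
following conditions:
\begin{enumerate}[label=(\alph*)]
\item $H^0(X,\Omega^q)=0$ for all $q>0$;
\item $A_0(X_K)=0$ for all algebraically closed fields $K\supset k$.
\end{enumerate}
Mumford and Roitman proved that (b) implies (a), see \cite{Mu}, \cite{Ro},
\cite{BlSr}. The converse, together with its variants for supports and for
correspondences, is the generalized Bloch conjecture for zero-cycles, see
\cite{Bl}, \cite{Vo}. For surfaces with $p_g=0$, proofs have been announced in
the preprints \cite{Gu} and \cite{OAI}. In higher dimension it is open.

Suppose now that $k$ has characteristic $p>0$. Mumford's argument rests on the
trace pairing, which becomes
\begin{equation}\label{intro:pairing}
H^0(X,\Omega^q)\otimes \CH_0(X_K)/p\longrightarrow \Omega^q_K .
\end{equation}
For $q>0$ the target vanishes if $K$ is perfect. It is therefore natural to let
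$K$ run through the \emph{separably} closed fields. For $K=k(X)^{\sep}$, the
pairing of $\omega$ with the generic point is $\omega$ itself. Hence a nonzero
form of positive degree prevents $A_0(X_K)$ from being $p$-divisible. Building
on work of Koll\'ar \cite{Ko1}, Totaro \cite{To} used the action of zero-cycles
on forms to disprove the stable rationality of many hypersurfaces. We will show
that there is no other obstruction to $p$-divisibility.
\end{para}

\begin{para}\label{intro:RSC}
Both sides of \eqref{intro:pairing} belong to the theory of reciprocity sheaves
of Kahn, Saito and Yamazaki \cite{KSY1}, \cite{KSY2}. A proper modulus pair
$(X,D)$ is a proper $k$-scheme $X$ with an effective Cartier divisor $D$ such
that $U=X\setminus|D|$ is smooth. It determines a quotient $h_0(X,D)$ of the
presheaf with transfers $\Ztr(U)$, whose value on a field $K$ is the Chow group
of zero-cycles with modulus $\CH_0(X_K|D_K)$. For a presheaf with transfers $G$
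put
\[\widetilde G(X,D)=\Hom(h_0(X,D),G)\subset G(U).\]
Then $G$ is a \emph{reciprocity presheaf} if these subgroups exhaust $G(U)$ for
every smooth $U$. All $\A^1$-invariant presheaves with transfers, all smooth
commutative algebraic groups and the sheaves $\Omega^q$ are examples.

For a given reciprocity sheaf $G$, the purity theorem of R\"ulling and Saito
\cite[Theorem 1.6]{RS} describes $\widetilde G(X,D)$ by conditions at the
generic points of $D$, when $X$ is smooth projective and $|D|$ has simple
normal crossings. To pass from this to information on $h_0(X,D)$ itself, one
has to know which sheaves $G$ there are. This is the question we address.
\end{para}

\begin{defn}\label{defn:etRSC}
An \emph{\'etale reciprocity sheaf} is a sheaf with transfers which is
isomorphic to the \'etale sheafification $G_\et$ of a reciprocity presheaf $G$.
It is \emph{torsion} if each of its sections has finite order. It is
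\emph{simple} if it is nonzero and has no \'etale subsheaves with transfers
other than $0$ and itself.
\end{defn}

From now on $k$ is algebraically closed of characteristic $p>0$. We denote by
$B^q\subset Z^q\subset\Omega^q$ the \'etale sheaves of locally exact and of
closed forms, with $B^0=0$. The subsheaf $\Omega^q_{\log}\subset\Omega^q$ is
generated \'etale locally by the forms
$\dlog g_1\wedge\dots\wedge\dlog g_q$; in particular $\Omega^0_{\log}=\Z/p$.

\begin{thm}\label{thm:simple}
\hspace{0pt}
\begin{enumerate}[label=(\arabic*)]
\item The simple torsion \'etale reciprocity sheaves over $k$ are
\[\Z/\ell\quad(\ell\text{ any prime}),\qquad
\Omega^q_{\log}\quad(q\ge1),\qquad B^q\quad(q\ge1),\]
and no two of these are isomorphic.
\item Every nonzero torsion \'etale reciprocity sheaf has a subsheaf with
transfers isomorphic to $\Z/\ell$, to $\Omega^q_{\log}$, or to $\Omega^q/N$
with $B^q\subset N\subset Z^q$.
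\end{enumerate}
\end{thm}

For torsion prime to $p$ this is the rigidity theorem of Suslin and
Suslin--Voevodsky (\cite{Su}, \cite{SV}), which applies to reciprocity sheaves
by a result of Binda, Cao, Kai and Sugiyama \cite[Theorem 3.5]{BCKS}. The new
case is that of $p$-torsion. It may be compared with the list $\Z/p$, $\mu_p$,
$\alpha_p$ of simple finite commutative group schemes of $p$-power order.
Indeed, $\Omega^1_{\log}$ and $B^1$ are the \'etale sheaves associated with
$H^1_\fppf(-,\mu_p)$ and $H^1_\fppf(-,\alpha_p)$.

All simple $p$-torsion sheaves in the list embed into some $\Omega^q$. This
gives the following result, in which neither $X$ nor $D$ is subject to any
condition on its singularities.

\begin{thm}\label{thm:forms}
Let $(X,D)$ be a proper modulus pair and $U=X\setminus|D|$. Let
$(\Gamma_i)_{i\in I}$ be a family of finite correspondences from smooth
$k$-schemes $Y_i$ to $U$. The following conditions are equivalent:
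\begin{enumerate}[label=(\roman*)]
\item for every separably closed field $K\supset k$, the $\Gamma_i$ induce a
surjection
\[\bigoplus_{i\in I} Z_0(Y_{i,K})\longrightarrow\CH_0(X_K|D_K)/p;\]
\item for every $q\ge0$, the $\Gamma_i$ induce an injection
\[\widetilde{\Omega^q}(X,D)\longrightarrow\prod_{i\in I}H^0(Y_i,\Omega^q).\]
\end{enumerate}
\end{thm}

For $D=\emptyset$ we obtain Bloch's conjecture modulo $p$.

\begin{thm}\label{thm:bloch}
Let $X$ be a smooth proper connected $k$-scheme, and let $K$ run through the
separably closed fields containing $k$.
\begin{enumerate}[label=(\arabic*)]
\item The following conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $H^0(X,\Omega^q)=0$ for all $q>0$;
\item $F(X)=F(k)$ for all torsion \'etale reciprocity sheaves $F$;
\item $A_0(X_K)$ is divisible for all $K$.
\end{enumerate}
\item Let $r\ge0$. We have $H^0(X,\Omega^q)=0$ for all $q>r$ if and only if
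there is a closed subscheme $Y\subset X$ of dimension $\le r$ such that
$\CH_0(Y_K)\to\CH_0(X_K)/p$ is surjective for all $K$.
\item Let $X'$ be smooth, proper and connected, and
$\Gamma\in\CH^{\dim X}(X'\times X)$. The map
$\Gamma_*:\CH_0(X'_K)\to\CH_0(X_K)/p$ is surjective for all $K$ if and only if
$\Gamma^*$ is injective on $H^0(X,\Omega^q)$ for all $q\ge0$.
\end{enumerate}
\end{thm}

Surjectivity modulo $p$ implies surjectivity modulo all powers of $p$. For a
Fano variety, divisibility in (1) forces $A_0(X_K)=0$, see Corollary
\ref{cor:fano}. In the introduction of \cite{BRS} it is asked whether
reciprocity sheaves other than $\Omega^q$, such as quotients of $\Omega^q$,
detect new varieties which are not stably rational. By (1), a torsion
reciprocity sheaf which is separated for the \'etale topology has nonconstant
sections on a smooth proper variety only if some $\Omega^q$ has.

Our method sees only torsion. It says nothing about sheaves of $\Q$-vector
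spaces, and so it does not prove Bloch's conjecture with rational coefficients.
It also says nothing about sheaves which vanish \'etale locally, such as the
Brauer group.

\begin{para}
Here is an outline of the proof of Theorem \ref{thm:simple}. In section
\ref{sec:curves} we show that sections of $G_\et$ still have a modulus on every
curve over a separably closed field. This uses an analogue of Hasse's norm
theorem, which comes from Grothendieck's vanishing theorem for the Brauer group
of a proper curve.

Let $F\neq0$ be killed by $p$, and let $r$ be the least dimension of a smooth
scheme on which $F$ has a nonzero section. As in Suslin's proof of rigidity, a
section over a curve gives a map from a generalized Jacobian $J$ to $F$. The
\'etale sheaf $J/p$ need not vanish, but it is built from quotients of $\G_a$
and $\G_m$. Repeating this $r$ times, we obtain in section \ref{sec:symbols} a
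nonzero multilinear map from a product of $r$ such groups to $F$. Multilinear
maps of this kind are studied in \cite{KY}, \cite{IR} and \cite{RSY}. The point
here is that the relations defining Milnor $K$-theory, and forms modulo exact
forms, live in dimension $r-1$. They therefore hold by the choice of $r$, and
we get a nonzero map to $F$ from $\Omega^r_{\log}$ or from
$\Omega^{r-1}/B^{r-1}$.

In section \ref{sec:simple} we determine the simple quotients of these two
sheaves. The main step is that any single non-closed form generates
$\Omega^q/B^q$. Theorems \ref{thm:forms} and \ref{thm:bloch} follow in section
\ref{sec:cycles} by passing to a simple quotient.
\end{para}

\begin{nota}
We write $\Sm$ for the category of smooth separated $k$-schemes of finite type,
$\Cor$ for the category of finite correspondences, and $\PST$, $\EST$ and
$\RSC$ for the categories of presheaves with transfers, \'etale sheaves with
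transfers and reciprocity presheaves. All fields contain $k$. A
\emph{separably closed function field} is a separable closure of a finitely
generated extension of $k$.

A \emph{curve} over a field $K$ is a regular integral separated $K$-scheme $C$
of finite type and dimension one; it need not be smooth over $K$. Its regular
compactification is $\ol C$. If $\fm$ is an effective divisor on $\ol C$ and
$f\in K(C)^\times$, then $f\equiv1\bmod\fm$ means that
$v_x(f-1)\ge v_x(\fm)$ for all $x\in|\fm|$.
\end{nota}

\section{Preliminaries}

In this section we state the known results on transfers, reciprocity and
differential forms which will be used.

\begin{para}\label{para:fields}
The \'etale sheafification of a presheaf with transfers has transfers, the
category $\EST$ is abelian, and $G\mapsto G_\et$ is an exact functor
$\PST\to\EST$, left adjoint to the inclusion \cite[Lecture 6]{MVW}.

As $k$ is perfect, every field $K$ is a filtered union of smooth $k$-algebras.
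We extend $G\in\PST$ by colimits to fields, to smooth schemes over fields, and
to the henselian local rings of such schemes. If $F\in\EST$, its restriction
$F_K$ to smooth $K$-schemes is an \'etale sheaf. If $K$ is separably closed,
then $G(K)=G_\et(K)$.

For $U\in\Sm$ we have $\Ztr(U)(K)=Z_0(U_K)$. Thus $a\in G(U)$ defines
homomorphisms
\[a_K:Z_0(U_K)\to G(K),\]
which are compatible with field extensions. For a closed point $w\in U_K$ we
have $a_K(w)=\Tr_{K(w)/K}(a(w))$, where $a(w)\in G(K(w))$ is the pullback of
$a$ and $\Tr$ is the transfer.
\end{para}

\begin{para}\label{para:RSC}
We need the following facts on reciprocity presheaves.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $\RSC$ is stable under subobjects and quotients in $\PST$. It
contains $h_0(X,D)$ and $\Omega^q$. See \cite[\S\S2.2, 2.3, 3.2]{KSY2} and
R\"ulling's Appendix A to \cite{KSY1}.
\item\label{R2} If $G\in\RSC$ and $U'\subset U$ is a dense open in $\Sm$, then
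$G_\Nis(U)\to G_\Nis(U')$ is injective. See
\cite[Theorems 0.1 and 3.1]{Sa}.
\item\label{R3} $h_0(X,D)(K)=\CH_0(X_K|D_K)$. This is the quotient of
$Z_0(U_K)$ by the divisors of the functions $f\equiv1\bmod D$ on the
normalizations of those integral one-dimensional closed subschemes of $X_K$
which meet $U_K$. See \cite[Theorem 3.3]{BS} and \cite[1.2]{RS}.
\end{enumerate}
For $X$ smooth and proper we write $h_0(X)=h_0(X,\emptyset)$. Since
$(X,\emptyset)$ is the only proper modulus pair with interior $X$, we have
$\Hom(h_0(X),G)=G(X)$ for $G\in\RSC$.

\'Etale reciprocity sheaves are stable under subobjects and quotients in
$\EST$. Indeed, if $F'\subset G_\et$ has preimage $G'\subset G$, then
$F'=G'_\et$ and $G_\et/F'=(G/G')_\et$.
\end{para}

\begin{para}\label{para:forms}
The subsheaves $B^q$, $Z^q$ and $\Omega^q_{\log}$ of $\Omega^q$ are stable under
transfers, and $d$ induces an isomorphism $\Omega^q/Z^q\cong B^{q+1}$ in
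$\EST$, see \cite[Appendix A]{KSY1} and \cite[\S11.1]{BRS}. Quotients of these
sheaves are always formed in $\EST$. For a field $L$ we have the following two
presentations.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The map $\dlog:K^M_q(L)/p\to\Omega^q_L$ is injective
(Bloch--Kato--Gabber, \cite[Theorem 2.1]{BK}).
\item\label{P2} The map
\[L\otimes(L^\times)^{\otimes q}\to\Omega^q_L/d\Omega^{q-1}_L,\qquad
x\otimes g_1\otimes\dots\otimes g_q\mapsto
x\dlog g_1\wedge\dots\wedge\dlog g_q,\]
is surjective. Its kernel is generated by the tensors in which two of the
entries $x,g_1,\dots,g_q$ coincide.
\end{enumerate}
The second follows from \cite[Lemma 4.2]{BK}. That lemma presents $\Omega^q_L$
as the quotient by the tensors with $g_i=g_j$ for some $i\ne j$, and by certain
sums of tensors with $x=g_1$. The tensors with $x=g_i$ for some $i$ map to
generators of $d\Omega^{q-1}_L$.
\end{para}

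\section{Moduli on curves and the \'etale topology}\label{sec:curves}

In this section $\ell$ is a prime number; the case $\ell=p$ is allowed.

\begin{defn}\label{defn:adm}
Let $C$ be a curve over a field. A homomorphism $\phi:Z_0(C)\to M$ to an
abelian group \emph{has a modulus} if there is an effective divisor $\fm$ with
support $\ol C\setminus C$ such that $\phi(\div f)=0$ whenever
$f\equiv1\bmod\fm$.

We call $F\in\EST$ \emph{admissible} if $\ell F=0$ and the following conditions
hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $F(U)\to F(U')$ is injective for all dense opens $U'\subset U$
in $\Sm$.
\item\label{A2} Let $U\in\Sm$ and $a\in F(U)$. For every curve $C$ over a
separably closed field $K$ and every $k$-morphism $C\to U$, the composite
\[Z_0(C)\to Z_0(U_K)\xrightarrow{a_K}F(K)\]
has a modulus.
\end{enumerate}
\end{defn}

Let $F$ be admissible. By \ref{A1} and the sheaf property, pullback along a
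dominant \'etale morphism is injective. Passing to the colimit, we find that
\begin{equation}\label{eq:inj}
F(S)\to F(K(S)^{\sep})\quad\text{is injective}
\end{equation}
for every connected smooth scheme $S$ over a field $K$. In particular, $F=0$ if
$F$ vanishes on all separably closed function fields.

\begin{prop}\label{prop:adm}
Every \'etale reciprocity sheaf killed by $\ell$ is admissible.
\end{prop}

The proof requires two lemmas. The first is a form of Hasse's norm theorem with
approximation.

\begin{lem}\label{lem:norm}
Let $\ol C'\to\ol C$ be a finite surjective morphism of proper curves over a
separably closed field. Assume that the extension $E'/E$ of function fields is
cyclic. Given an effective divisor $\fn$ on $\ol C'$, there is an effective
divisor $\fm$ on $\ol C$ such that every $f\in E^\times$ with
$f\equiv1\bmod\fm$ is the norm of an $h\in E'^\times$ with $h\equiv1\bmod\fn$.
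\end{lem}

\begin{proof}
For a closed point $x\in\ol C$ let $E_x$ be the fraction field of the henselian
local ring at $x$, and put $E'_x=E'\otimes_EE_x$. This local ring is strictly
henselian. Let $\Sigma\subset\ol C$ be a finite set containing the branch
points and the image of $|\fn|$. For $x\notin\Sigma$ the algebra $E'_x$ is
split.

Choose $c\in E'$ with nonzero trace. The polynomial $\Nm(1+tc)$ has nonzero
derivative at $t=0$. By Hensel's lemma, the norm $E'_x\to E_x$ therefore maps
neighborhoods of $1$ to neighborhoods of $1$. So we can choose $\fm$, with
support $\Sigma$, such that for each $f\equiv1\bmod\fm$ and each $x\in\Sigma$
we have $f=\Nm(u_x)$ with $u_x\in E_x'^\times$ and $u_x\equiv1\bmod\fn$.

For such an $f$, the cyclic algebra $(E'/E,f)$ is split by every $E_x$. The
localization sequence
\[H^2(\ol C_\et,\G_m)\to\Br(E)\to\bigoplus_x\Br(E_x)\]
is exact. Its first term vanishes, because $\ol C$ is a proper curve over a
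separably closed field \cite[Corollaire 5.8]{Gr}. Hence $f=\Nm(h_0)$ for some
$h_0\in E'^\times$.

Let $\sigma$ generate the Galois group. By Hilbert's Theorem 90 we have
$h_0/u_x=\sigma(w_x)/w_x$ with $w_x\in E_x'^\times$. Choose $w\in E'^\times$
sufficiently close to $w_x$ for all $x\in\Sigma$. Then $h=h_0w/\sigma(w)$ has
norm $f$ and is close to each $u_x$, so that $h\equiv1\bmod\fn$.
\end{proof}

\begin{lem}\label{lem:local}
Let $C$ be a curve over a separably closed field $K$, and let
$\phi:Z_0(C)\to M$ be a homomorphism with $\ell M=0$. Let $(\pi_i:C_i\to C)_i$
be an \'etale covering by curves. If every $\phi\circ\pi_{i*}$ has a modulus,
then so has $\phi$.
\end{lem}

\begin{proof}
Let $\fm_i$ be a modulus for $\phi\circ\pi_{i*}$, and put $E=K(C)$ and
$E_i=K(C_i)$. Then
\begin{equation}\label{eq:normkill}
\phi(\div\Nm_{E_i/E}(h))=0\quad\text{for }h\in E_i^\times,\
h\equiv1\bmod\fm_i.
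\end{equation}

\emph{Step 1. There is an effective divisor $\fm'$ on $\ol C$, whose support
contains $\ol C\setminus C$, such that $\phi(\div f)=0$ for
$f\equiv1\bmod\fm'$.}

Fix one index $i$. Let $E'$ be a Galois closure of $E_i/E$, and let $\fn$ be
the pullback of $\fm_i$ to the proper curve with function field $E'$. If
$h\equiv1\bmod\fn$, then $\Nm_{E'/E_i}(h)\equiv1\bmod\fm_i$, and hence
$\phi(\div\Nm_{E'/E}(h))=0$.

Let $E''\subset E'$ be the fixed field of an $\ell$-Sylow subgroup. Then
$E'/E''$ is a tower of cyclic extensions, and $e=[E'':E]$ is prime to $\ell$.
Apply Lemma \ref{lem:norm} to each step of the tower. For $\fm'$ large enough,
every $f\in E^\times$ with $f\equiv1\bmod\fm'$ is then of the form
$\Nm_{E'/E''}(h)$ with $h\equiv1\bmod\fn$. Thus $f^e=\Nm_{E'/E}(h)$, so that
$e\cdot\phi(\div f)=0$. This proves Step 1.

\emph{Step 2. The part $\fm$ of $\fm'$ supported on $\ol C\setminus C$ is a
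modulus for $\phi$.}

Let $f\equiv1\bmod\fm$. For each $x\in|\fm'|\cap C$ choose an index $i$ and a
point $y\in C_i$ above $x$. The henselian local rings at $x$ and $y$ are equal.
By weak approximation there is an $h_x\in E_i^\times$ which is close to $f$ at
$y$, close to $1$ at the other points of $\ol C_i$ above $|\fm'|$, and close to
$1$ at the points of $|\fm_i|$. Its norm $f_x\in E^\times$ is close to $f$ at
$x$ and close to $1$ at the other points of $|\fm'|$. If the approximations are
good enough, then $\phi(\div f_x)=0$ by \eqref{eq:normkill}, and
$f/\prod_xf_x\equiv1\bmod\fm'$. Step 1 now gives $\phi(\div f)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Write $F=G_\et$ with $G\in\RSC$. By \ref{R1} we may replace $G$ by its image in
$F$, and so assume $G\subset F$.

Let $a\in F(U)$ vanish on a dense open subset. To show that $a=0$ we may pass
to an \'etale covering and assume $a\in G(U)$. By \ref{R2} the image of $a$ in
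$G_\Nis(U)$ is zero. As $G\to F$ factors through $G_\Nis$, this proves
\ref{A1}.

For \ref{A2}, Lemma \ref{lem:local} again allows us to assume $a\in G(U)$. Then
$a\in\widetilde G(X,D)$ for some proper modulus pair $(X,D)$ with interior $U$.
The map $C\to U_K$ extends to $\gamma:\ol C\to X_K$. Let
$f\equiv1\bmod\gamma^*D+(\ol C\setminus C)$. If $\gamma$ is constant, then
$\gamma_*\div f=0$, because $\div f$ has degree zero. Otherwise
$\gamma_*\div f$ is the divisor of the norm of $f$ to the normalization of
$\gamma(\ol C)$, and this norm is $\equiv1\bmod D$. In both cases
$a_K(\gamma_*\div f)=0$ by \ref{R3}.
\end{proof}

\begin{para}
Let $H$ be $\G_a$ or $\G_m$, with group law $\mu$. For $F\in\EST$ we define
$F^H\in\EST$ as the sheaf of sections which are additive in $H$:
\[F^H(U)=\Ker\bigl(\mu^*-p_1^*-p_2^*:F(H\times U)\to
F(H\times H\times U)\bigr).\]
For a field $K$, the group $F^H(K)$ is the group of homomorphisms $H_K\to F_K$
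of abelian sheaves on smooth $K$-schemes.
\end{para}

\begin{lem}\label{lem:FH}
If $F$ is admissible, then so is $F^H$.
\end{lem}

\begin{proof}
Only \ref{A2} needs an argument. Let $a\in F^H(U)$, and let $C\to U$ and $K$ be
as in \ref{A2}. Put $L=K(H)^{\sep}$. As $L/K$ is a regular extension, $C_L$ is
a curve with regular compactification $\ol C_L$. The generic point of $H_K$
gives a morphism $C_L\to H\times U$. The two composites
\[Z_0(C)\to F^H(K)\subset F(H_K)\to F(L)\quad\text{and}\quad
Z_0(C)\to Z_0(C_L)\xrightarrow{a_L}F(L)\]
agree. The second one has a modulus, by \ref{A2} for $F$. Since
$F(H_K)\to F(L)$ is injective by \eqref{eq:inj}, the lemma follows.
\end{proof}

The next lemma produces morphisms of sheaves with transfers from relations
over fields. No compatibility with transfers has to be assumed.

\begin{lem}\label{lem:extend}
Let $P\in\EST$, $T\in\Sm$ and $e\in P(T)$. Assume that the pullbacks of $e$
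along morphisms in $\Sm$ generate $P$ as an \'etale sheaf of abelian groups.
Let $F$ be admissible and $b\in F(T)$. Assume that for every separably closed
function field $L$ we have
\[\Ker\bigl(e:\Z[T(L)]\to P(L)\bigr)\subset
\Ker\bigl(b:\Z[T(L)]\to F(L)\bigr).\]
Then there is a morphism $\theta:P\to F$ in $\EST$ with $\theta(e)=b$.
\end{lem}

\begin{proof}
By \eqref{eq:inj}, the inclusion of kernels also holds with $L$ replaced by any
$S\in\Sm$. Sheafifying, we obtain a morphism $\theta:P\to F$ of abelian
\'etale sheaves on $\Sm$ with $\theta(e)=b$.

It remains to see that $\theta$ commutes with finite correspondences. By
\eqref{eq:inj} and \ref{para:fields}, it suffices to show that $\theta$
commutes with $\Tr_{L'/L}$ for finite extensions $L'/L$ of separably closed
function fields. By transitivity we may assume $L'=L(t^{1/p})$ with
$t\in L\setminus L^p$. We deform this extension to a separable one. The
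morphism
\[\G_{m,L}=\Spec L[s,\tau]/(\tau^p+s\tau-t)\longrightarrow\Spec L[s]\]
is finite and flat. It is \'etale over $s\ne0$, and its fiber over $s=0$ is
$\Spec L'$. Let $R\subset R'$ be the henselian local rings at $s=0$. They are
strictly henselian, with residue fields $L$ and $L'$.

The map $T(R')\to T(L')$ is surjective, and $T(L')$ generates $P(L')$. So any
element of $P(L')$ lifts to some $c\in P(R')$. Consider
\[\delta=\theta(\Tr_{R'/R}\,c)-\Tr_{R'/R}\,\theta(c)\in F(R).\]
Over $\Frac(R)^{\sep}$ the transfer becomes a sum of $p$ pullbacks, so $\delta$
vanishes there. Thus $\delta=0$ by \eqref{eq:inj}. Restricting to $s=0$ gives
the assertion.
\end{proof}

\section{Symbols in the lowest dimension}\label{sec:symbols}

In this section $F$ is a nonzero admissible sheaf, killed by the prime $\ell$.
We put
\[r(F)=\min\{\dim U\mid U\in\Sm,\ F(U)\ne0\}.\]

\begin{prop}\label{prop:curve}
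Let $\ol C$ be a smooth proper curve over a separably closed field $K$. Let
$\Sigma\subset\ol C(K)$ be finite and nonempty, and put
$C=\ol C\setminus\Sigma$. Assume $F(K)=0$ and $F(C)\ne0$. Then $\ell=p$, and
$F^H(K)\ne0$ for $H=\G_a$ or for $H=\G_m$.
\end{prop}

\begin{proof}
Let $\K$ be a separable closure of $K(t_1,t_2,\dots)$. If $S$ is a connected
smooth $K$-scheme, then $\K$ is $K$-isomorphic to the union of the fields
$K(S\times\A^n)^{\sep}$. By \eqref{eq:inj}, a section of $F$ over a smooth
$K$-scheme is therefore determined by its values at $\K$-points.

\emph{Step 1. A nonzero homomorphism from a generalized Jacobian.}
Let $0\ne a\in F(C)$. By \ref{A2}, the map $a_\K:Z_0(C_\K)\to F(\K)$ has a
modulus of the form $m\Sigma$. Let $J$ be the generalized Jacobian of
$(\ol C,m\Sigma)$ over $K$, see \cite[Chapitre V]{Se}. It is an extension of
the Jacobian $A$ of $\ol C$ by a smooth group which has a composition series
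with quotients $\G_a$ and $\G_m$. Its group of $\K$-points is the group of
degree zero divisors on $C_\K$, modulo the divisors of functions
$\equiv1\bmod m\Sigma$. Thus $a_\K$ induces a homomorphism $J(\K)\to F(\K)$.

Fix $x_0\in C(K)$ and let $g=\dim J$. The map $C^g\to J$,
$(x_i)\mapsto\sum(x_i-x_0)$, induces a birational map from the symmetric power,
so it is \'etale on a dense open $W_0$. Hence the sum map
$W=W_0\times W_0\to J$ is smooth and surjective. Note that $a(x_0)=0$, since
$F(K)=0$. The two pullbacks of $\sum_{i=1}^{2g}p_i^*a\in F(W)$ to the smooth
$K$-scheme $W\times_JW$ therefore agree on $\K$-points, and so they are equal.
A smooth surjection has sections \'etale locally, so this element descends to
$\alpha\in F(J)$. On $\K$-points, $\alpha$ is the homomorphism induced by
$a_\K$. It follows that $\alpha$ is additive and pulls back to $a$ along
$x\mapsto x-x_0$. We have obtained a nonzero homomorphism
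\[\alpha:J\to F_K\]
of abelian \'etale sheaves on smooth $K$-schemes.

If $\ell\ne p$, then multiplication by $\ell$ on $J$ is \'etale and surjective,
which forces $\alpha=0$. Thus $\ell=p$.

\emph{Step 2. D\'evissage.}
The terms of the composition series of $J$ are smooth, so its quotients are
also quotients as \'etale sheaves. Take the first term on which $\alpha$ is
nonzero. We get a nonzero homomorphism to $F_K$ from $\G_a$, from $\G_m$, or
from $A$. Only the last case has to be considered further. In this case the
homomorphism factors through the \'etale sheaf $A/pA$.

For a finite commutative $K$-group scheme $N$, let $\sH(N)$ be the \'etale sheaf
on smooth $K$-schemes associated with $H^1_\fppf(-,N)$. The higher flat
cohomology of a smooth commutative group scheme vanishes \'etale locally
\cite[Th\'eor\`eme 11.7]{Gr}. This has three consequences:
\begin{enumerate}[label=(\alph*)]
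\item $\sH(A[p])=A/pA$;
\item $\sH(\Z/p)=0$, while $\sH(\mu_p)$ and $\sH(\alpha_p)$ are quotients of
$\G_m$ and $\G_a$, respectively;
\item for $N'\subset N\subset A[p]$ the sequence
$\sH(N')\to\sH(N)\to\sH(N/N')\to0$ is exact.
\end{enumerate}
For (c), the sequence $0\to N'\to A\to A/N'\to0$ shows that
$H^2_\fppf(-,N')$ vanishes \'etale locally.

As $K$ is separably closed, $A[p]$ has a composition series $(N_i)$ with
quotients $\Z/p$, $\mu_p$ and $\alpha_p$. Let $i$ be minimal such that
$\sH(N_i)\to A/pA\to F_K$ is nonzero. By (c) this map factors through
$\sH(N_i/N_{i-1})$, and we conclude by (b).
\end{proof}

\begin{defn}
Put $r=r(F)$. A \emph{symbol} of $F$ is a nonzero section
\[b\in F(T),\qquad T=H_1\times\dots\times H_r,\quad H_i\in\{\G_a,\G_m\},\]
which is additive in each of the $r$ variables. For $r=0$ this means a nonzero
element of $F(k)$.
\end{defn}

We write $b(x_1,\dots,x_r)$ for the pullback of $b$ along a point
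$(x_1,\dots,x_r)$ of $T$. By the definition of $r$,
\begin{equation}\label{eq:hyper}
b\text{ vanishes on every smooth hypersurface in }T.
\end{equation}

\begin{prop}\label{prop:symbol}
The sheaf $F$ has a symbol. If $r(F)>0$, then $\ell=p$.
\end{prop}

\begin{proof}
We use induction on $r=r(F)$, the case $r=0$ being clear. Let $r>0$, and let
$U$ be connected of dimension $r$ with $F(U)\ne0$. By \ref{A1} we may shrink
$U$. By Artin's theorem \cite[Expos\'e XI, Proposition 3.3]{SGA4} we may thus
assume that there is an elementary fibration $U\to S$. This means that $U$ is
the complement of a divisor, finite \'etale and surjective over $S$, in a
smooth projective $S$-curve with geometrically connected fibers.

Let $K=k(S)^{\sep}$ and $C=U\times_S\Spec K$. We have $F(K)=0$, because
$\dim S=r-1$, and $F(C)\neq0$ by \eqref{eq:inj}. Proposition \ref{prop:curve}
gives $\ell=p$ and $F^H(K)\ne0$ for some $H$. So $r(F^H)\le r-1$. Equality
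holds, as $F^H(V)\subset F(H\times V)$ for all $V$. By Lemma \ref{lem:FH} and
induction, $F^H$ has a symbol. It is a symbol of $F$.
\end{proof}

\begin{lem}\label{lem:oneGa}
The sheaf $F$ has a symbol for which at most one of the $H_i$ equals $\G_a$.
\end{lem}

\begin{proof}
Let $b$ be a symbol with $H_1=H_2=\G_a$. It suffices to construct a symbol in
which $H_2$ is replaced by $\G_m$. We suppress the last $r-2$ variables from
the notation.

For $\lambda\in k^\times$ we have $b(z,\lambda z)=0$ by \eqref{eq:hyper}.
Substituting $z=x+y$ gives $b(x,\lambda y)+b(y,\lambda x)=0$. The case
$\lambda=1$ shows that $b$ is antisymmetric. Hence
\begin{equation}\label{eq:balanced}
b(x,\lambda y)=b(\lambda x,y).
\end{equation}
Define $b'\in F(\G_a\times\G_m\times H_3\times\dots\times H_r)$ by
\[b'(x,g)=b(x/g,\,g).\]
This is the pullback of $b$ along a dense open immersion, so it is nonzero by
\ref{A1}. It is additive in all variables other than $g$. Moreover,
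\eqref{eq:balanced} and \eqref{eq:hyper} give
\begin{equation}\label{eq:invariant}
b'(x,\lambda g)=b'(x,g)\quad(\lambda\in k^\times),\qquad b'(x,1)=0.
\end{equation}

It remains to show that $b'(x,gh)=b'(x,g)+b'(x,h)$. By \eqref{eq:inj} we may
take all variables in a separably closed field $L$. Fixing all of them except
the second, we get from $b'$ a homomorphism $\phi:Z_0(\G_{m,L})\to F(L)$. By
\ref{A2} it has a modulus $m(0+\infty)$. Choose $m\ge1$ minimal.

We claim that $m=1$. Otherwise put $i=m-1\ge1$, and choose $\lambda\in k^\times$
with $\lambda^i\ne1$. Let $f\in L(t)^\times$ with $f\equiv1\bmod i(0+\infty)$,
and write
\[f=1+ct^i+\cdots\ \text{ at }0,\qquad f=1+c't^{-i}+\cdots\ \text{ at }\infty.\]
Choose $u\in L(t)^\times$ with $u\equiv1\bmod i(0+\infty)$, whose corresponding
coefficients are $c/(\lambda^i-1)$ and $c'/(\lambda^{-i}-1)$. Then
\[f(t)\,u(t)/u(\lambda t)\equiv1\bmod m(0+\infty).\]
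By \eqref{eq:invariant} we have $\phi(\div u(\lambda t))=\phi(\div u(t))$, and
therefore $\phi(\div f)=0$. This contradicts the minimality of $m$.

So $\phi$ kills the divisor of $(t-gh)(t-1)/((t-g)(t-h))$, a function which
takes the value $1$ at $0$ and at $\infty$. Since $b'(x,1)=0$, this is the
required identity.
\end{proof}

\begin{thm}\label{thm:source}
Let $F\ne0$ be admissible and $r=r(F)$. If $r=0$, there is a nonzero morphism
$\Z/\ell\to F$ in $\EST$. If $r>0$, there is a nonzero morphism
\[\Omega^r_{\log}\to F\qquad\text{or}\qquad\Omega^{r-1}/B^{r-1}\to F\]
in $\EST$.
\end{thm}

\begin{proof}
For $r=0$ take the morphism defined by a nonzero element of $F(k)$. Let $r>0$,
so that $pF=0$. By Lemma \ref{lem:oneGa} there is a symbol $b\in F(T)$ with
$T=\G_m^r$ or $T=\G_a\times\G_m^{r-1}$. Let $L$ be a separably closed function
field.

In the first case, $b$ is a multilinear map on $(L^\times)^r$. By
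\eqref{eq:hyper} it vanishes on the tuples with $g_i+g_j=1$ for some $i\ne j$.
So it factors through $K^M_r(L)/p$. In view of \ref{P1}, Lemma \ref{lem:extend}
applies to $P=\Omega^r_{\log}$ and $e=\dlog g_1\wedge\dots\wedge\dlog g_r$.

In the second case, $b$ is a multilinear map on $L\times(L^\times)^{r-1}$. By
\eqref{eq:hyper} it vanishes on the tuples with two equal entries. In view of
\ref{P2}, Lemma \ref{lem:extend} applies to $P=\Omega^{r-1}/B^{r-1}$ and
$e=x\dlog g_1\wedge\dots\wedge\dlog g_{r-1}$. Here the pullbacks of $e$
generate $P$, because a local ring is additively generated by its units.
\end{proof}

\section{The simple sheaves}\label{sec:simple}

In this section we prove Theorem \ref{thm:simple}. The proof of the next
proposition treats $\Omega^q_L$ as a vector group over $L^p$, a point of view
familiar from Kato's duality theory \cite{Ka}.

\begin{prop}\label{prop:cartan}
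Let $q\ge0$, and let $N\subset\Omega^q$ be a subobject in $\EST$ with
$B^q\subset N$ and $N\not\subset Z^q$. Then $N=\Omega^q$.
\end{prop}

\begin{proof}
The sheaf $\Omega^q/N$ is admissible by Proposition \ref{prop:adm}. So it
suffices to prove $N(L)=\Omega^q_L$ for every separably closed function field
$L$. Let $t_1,\dots,t_n$ be a separating transcendence basis of $L/k$. The forms
$dt_I$, for $I\subset\{1,\dots,n\}$ with $|I|=q$, are an $L$-basis of
$\Omega^q_L$.

By assumption there is a form $\omega\in N(U)$ with $d\omega\ne0$. After
shrinking $U$, we may assume that $U$ is affine and carries a vector field
$\partial$ for which the contraction $\eta=\iota_\partial d\omega$ is a nonzero
$q$-form. Choose a smooth connected locally closed subscheme $Y\subset U$ of
dimension $q$ with $\eta_{|Y}\ne0$. For each $I$, a separating transcendence
basis of $k(Y)$ gives an isomorphism
$k(Y)^{\sep}\cong k(t_i:i\in I)^{\sep}\subset L$. This defines a point
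$\varphi_I\in U(L)$ with
\begin{equation}\label{eq:span}
\varphi_I^*\eta\in L^\times\cdot dt_I.
\end{equation}

The field $L_0=L^p$ is separably closed, contains $k$, and has finite index in
$L$. Let $\sU$ be the Weil restriction of $U_L$ from $L$ to $L_0$; it is a
smooth $L_0$-scheme. Let $V$ be the vector group over $L_0$ associated with the
finite dimensional $L_0$-vector space $\Omega^q_L/d\Omega^{q-1}_L$. For an
$L_0$-algebra $R$ and a point $\psi\in\sU(R)=U(R\otimes_{L_0}L)$ we have
\[\psi^*\omega\in\Omega^q_{R\otimes_{L_0}L/R}=R\otimes_{L_0}\Omega^q_L.\]
We therefore get a morphism of smooth $L_0$-schemes
\[\Phi:\prod_I\sU\to V,\qquad(\psi_I)_I\mapsto\sum_I\psi_I^*\omega.\]

For $c\in L$, the derivation $c\cdot(\varphi_I^*\circ\partial)$ is a tangent
vector of $\sU$ at $\varphi_I$. By Cartan's formula, the derivative of
$\psi\mapsto\psi^*\omega$ in this direction is
\[c\,\varphi_I^*(\iota_\partial d\omega)+
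d\bigl(c\,\varphi_I^*(\iota_\partial\omega)\bigr)\equiv c\,\varphi_I^*\eta
\mod d\Omega^{q-1}_L.\]
By \eqref{eq:span} the differential of $\Phi$ at $(\varphi_I)_I$ is surjective.
So $\Phi$ is smooth on a nonempty open subset, whose image is a dense open
$O\subset V$.

Since $L_0$ is separably closed, every point of $O(L_0)$ lifts to an
$L_0$-point of $\prod_I\sU$. For $\psi\in\sU(L_0)=U(L)$ we have
$\psi^*\omega\in N(L)$. Hence the subgroup $N(L)/d\Omega^{q-1}_L$ of $V(L_0)$
contains $O(L_0)$. As $L_0$ is infinite, every element of $V(L_0)$ is a
difference of two elements of $O(L_0)$. Thus $N(L)=\Omega^q_L$.
\end{proof}

\begin{lem}\label{lem:torus}
The group $\Omega^q_{\log}(\G_m^r)$ is the $\F_p$-vector space with basis
$\dlog t_I=\bigwedge_{i\in I}\dlog t_i$, for $I\subset\{1,\dots,r\}$ with
$|I|=q$.
\end{lem}

\begin{proof}
Grade $\Omega^q(\G_m^r)$ by $\Z^r$, with $t^\nu\dlog t_I$ in degree $\nu$. A
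logarithmic form is closed and is fixed by the Cartier operator. The
homogeneous components of a closed form are closed. The Cartier operator maps
closed forms of degree $\nu$ to degree $\nu/p$, and kills them if
$\nu\notin p\Z^r$. Looking at a nonzero component for which $\nu$ has maximal
length, we see that a logarithmic form has degree $0$. It is thus of the form
$\sum c_I\dlog t_I$ with $c_I\in k$, and invariance under the Cartier operator
means $c_I\in\F_p$.
\end{proof}

\begin{prop}\label{prop:aresimple}
The sheaves $\Z/\ell$, $\Omega^q_{\log}$ and $B^q$, for $q\ge1$, are simple and
pairwise non-isomorphic.
\end{prop}

\begin{proof}
The sheaf $\Z/\ell$ is simple because every nonempty smooth scheme has a
$k$-point. Proposition \ref{prop:cartan} shows that
$B^q\cong\Omega^{q-1}/Z^{q-1}$ is simple.

Let $0\ne N\subset\Omega^q_{\log}$. The sheaf $N$ is admissible, so it has a
symbol $b\in N(T)$ with $T=\G_m^r$ or $T=\G_a\times\G_m^{r-1}$. By Lemma
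\ref{lem:torus} we have $b=\sum c_I\dlog t_I$ with $c_I\in\F_p$. By additivity,
$b$ vanishes when one of the variables is set equal to the neutral element.

Suppose that the first factor of $T$ is $\G_a$. Since $b$ has no pole along
$t_1=0$, it does not involve $t_1$. Then it equals its restriction to $t_1=0$,
which is zero. This is impossible, so $T=\G_m^r$. Setting $t_i=1$ shows that
$c_I=0$ if $i\notin I$. Hence $r=q$, and $b$ is a nonzero multiple of
$\dlog t_1\wedge\dots\wedge\dlog t_q$. This form generates $\Omega^q_{\log}$,
so $N=\Omega^q_{\log}$.

Finally, $r(\Z/\ell)=0$ and $r(\Omega^q_{\log})=r(B^q)=q$. The last two sheaves
differ, because $B^q(\A^q)\neq0$, whereas $\Omega^q_{\log}(\A^q)=0$ by Lemma
\ref{lem:torus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $F$ be a nonzero torsion \'etale reciprocity sheaf. For some prime $\ell$
the subsheaf $F[\ell]$ is nonzero, and it is admissible by Proposition
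\ref{prop:adm}. Theorem \ref{thm:source} gives a nonzero morphism $P\to F$,
where $P$ is $\Z/\ell$, $\Omega^q_{\log}$ or $\Omega^q/B^q$. In the first two
cases it is injective by Proposition \ref{prop:aresimple}. In the third case
its image is $\Omega^q/N$ with $B^q\subset N\ne\Omega^q$, and Proposition
\ref{prop:cartan} gives $N\subset Z^q$. This proves (2).

If $F$ is simple, it equals the subsheaf just found. In the third case it then
maps onto $\Omega^q/Z^q\cong B^{q+1}$, and this map must be an isomorphism.
Together with Proposition \ref{prop:aresimple} this proves (1).
\end{proof}

\section{An application to zero-cycles}\label{sec:cycles}

In this section we deduce Theorems \ref{thm:forms} and \ref{thm:bloch}. We use
the classification in the following form, which resembles Nakayama's lemma.

\begin{cor}\label{cor:nakayama}
Let $F\ne0$ be a torsion \'etale reciprocity sheaf which is generated in $\EST$
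by one section $a\in F(U)$, $U\in\Sm$. Then there is a morphism $\theta$ from
$F$ to some $\Omega^q$ with $q\ge0$, or to some $\Z/\ell$ with $\ell\ne p$, such
that $\theta(a)\ne0$.
\end{cor}

\begin{proof}
A subobject of $F$ is proper if and only if it does not contain $a$. The
sectionwise union of a chain of subobjects is again a sheaf, since all objects
of $\Sm$ are noetherian. By Zorn's lemma, $F$ therefore has a maximal proper
subobject. The quotient is simple and the image of $a$ in it is nonzero. Now
apply Theorem \ref{thm:simple}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Let $G\in\RSC$ be the cokernel of the map
\[\bigoplus_i\Ztr(Y_i)\to h_0(X,D)/p\]
defined by the $\Gamma_i$. By \ref{R3}, condition (i) says that $G(K)=0$ for
all separably closed fields $K$. Condition (ii) says that
$\Hom(G,\Omega^q)=0$ for all $q$.

A form on a connected $S\in\Sm$ is determined by its image in
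$\Omega^q_{k(S)^{\sep}}$. Hence (i) implies (ii). If (i) fails, then
$G_\et\ne0$. This sheaf is killed by $p$ and is a quotient of $\Ztr(U)$. By
Corollary \ref{cor:nakayama} it has a nonzero morphism to some $\Omega^q$, so
(ii) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bloch}]
(1) Fix $x_0\in X(k)$. Assume (i), and let $F$ be a torsion \'etale reciprocity
sheaf. For (ii) we have to show that every $a\in F(X)$ with $a(x_0)=0$
vanishes. If $a\ne0$, apply Corollary \ref{cor:nakayama} to the subobject
generated by $a$. We get a nonzero section of $\Omega^q$ or of $\Z/\ell$ over
$X$ whose pullback to $x_0$ is zero. As $X$ is proper and connected, this can
only be a form of degree $q>0$. That contradicts (i).

Assume (ii), and let $n\ge1$. Take $F=(h_0(X)/n)_\et$. The section defined by
the identity of $X$ is constant, so it equals the section defined by the
constant map to $x_0$. Evaluating on $z\in Z_0(X_K)$ gives
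$z=\deg(z)\,x_0$ in $\CH_0(X_K)/n$. Since $A_0(X_K)$ is a direct summand of
$\CH_0(X_K)$, it is $n$-divisible. This proves (iii).

Assume (iii), and let $\omega\in H^0(X,\Omega^q)$ with $q>0$. Let
$K=k(X)^{\sep}$, and let $\xi\in X(K)$ be the generic point. The map
$\omega_K:\CH_0(X_K)\to\Omega^q_K$ sends the $p$-divisible class $\xi-x_0$ to
the image of $\omega$ in $\Omega^q_K$. Hence $\omega=0$.

(2) Assume that the forms of degree $>r$ vanish. Every nonzero $q$-form is
nonzero on some smooth locally closed subscheme of dimension $q$. The spaces
$H^0(X,\Omega^q)$ are finite dimensional. So there are finitely many smooth
locally closed $Y_i\subset X$ of dimension $\le r$ such that
$H^0(X,\Omega^q)\to\prod_iH^0(Y_i,\Omega^q)$ is injective for all $q$. By
Theorem \ref{thm:forms}, the union $Y$ of their closures has the required
property.

Conversely, given $Y$, stratify it by smooth locally closed subschemes $Y_i$.
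By Theorem \ref{thm:forms}, $H^0(X,\Omega^q)$ embeds into
$\prod_iH^0(Y_i,\Omega^q)$, which is zero for $q>r$.

(3) A cycle representing $\Gamma$ restricts to a finite correspondence
$\Gamma_Y\in\Cor(Y,X)$ over a dense open $Y\subset X'$. It computes $\Gamma_*$
on $Z_0(Y_K)$, and it computes the restriction of $\Gamma^*\omega$ to $Y$. The
map $Z_0(Y_K)\to\CH_0(X'_K)$ is surjective by the moving lemma, and restriction
of forms to $Y$ is injective. So the assertion is Theorem \ref{thm:forms} for
the single correspondence $\Gamma_Y$.
\end{proof}

We record two further consequences. The first gives, modulo powers of $p$, the
predictions of Bloch's conjecture for Chow motives and for automorphisms.

\begin{cor}\label{cor:projector}
Let $X$ be a smooth proper connected $k$-scheme and $K$ a separably closed
field.
\begin{enumerate}[label=(\arabic*)]
\item If $\pi\in\CH^{\dim X}(X\times X)$ is a projector which acts as zero on
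$H^0(X,\Omega^q)$ for all $q\ge0$, then $\pi_*\CH_0(X_K)$ is $p$-divisible.
\item An automorphism $\sigma$ of $X$ of finite order $n$ prime to $p$ which
fixes all global differential forms acts as the identity on $\CH_0(X_K)/p^m$,
for all $m\ge1$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{thm:bloch}(3), the correspondence $1-\pi$ is surjective on
$\CH_0(X_K)/p$. Applying $\pi_*$ gives (1). The correspondence
$\sum_{i=0}^{n-1}\sigma^i$ acts on forms as multiplication by $n$. It is
therefore surjective on $\CH_0(X_K)/p$, and hence on $\CH_0(X_K)/p^m$. Its
image is fixed by $\sigma$, which gives (2).
\end{proof}

\begin{cor}\label{cor:fano}
Let $X$ be a smooth proper rationally chain connected $k$-scheme, for example a
smooth Fano variety \cite[V.2.13]{Ko2}, and let $x_0\in X(k)$. The following
conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $H^0(X,\Omega^q)=0$ for all $q>0$;
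\item $\deg:\CH_0(X_K)\to\Z$ is bijective for all separably closed fields $K$;
\item there is an \'etale morphism $V\to X$ with $V\ne\emptyset$ whose graph is
rationally equivalent to $V\times x_0$ in $V\times X$.
\end{enumerate}
\end{cor}

\begin{proof}
The group $A_0(X_K)$ vanishes for algebraically closed $K$. By the
decomposition of the diagonal \cite[Proposition 1]{BlSr}, there is thus an
integer $n\ge1$ which kills $A_0(X_K)$ for all fields $K$. A divisible group
killed by $n$ is zero, so (i) and (ii) are equivalent by Theorem
\ref{thm:bloch}(1).

Condition (iii) says that the generic point is rationally equivalent to $x_0$
over $k(X)^{\sep}$. It follows from (ii), and it implies (i) by the argument
for (iii)$\Rightarrow$(i) in the proof of Theorem \ref{thm:bloch}(1).
\end{proof}

\end{document}
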